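\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumerate}
\usepackage{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Mb}{\overline M}
\newcommand{\Mt}{M^{\mathrm{trop}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
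\title[Tropical compactification in every genus]{Moduli spaces of weighted stable curves as tropical compactifications in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In genus $0$, a Hassett space with heavy and light weights is the closure of its interior in the toric variety of the tropical moduli space. We prove the corresponding statement in every genus, answering a question of Cavalieri, Hampe, Markwig and Ranganathan. The torus is replaced by a mixed Shimura variety, and cross ratios by the periods of the mod $3$ homology cover. The tropical moduli space is the quotient of a unimodular fan by an arithmetic group, and the closure of the moduli space of smooth curves in the associated toroidal space is Hassett's compactification. This includes every Deligne--Mumford space $\Mb_{g,n}$. The proof rests on Torelli theorems valid for all tropical curves and all stable pointed curves. For the remaining weights, no period map has this property.
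\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix a genus $g$ and rational weights $w=(w_1,\dots,w_n)$ in $(0,1]$ with $2g-2+\sum w_i>0$. A connected nodal complex curve $C$ of genus $g$ with smooth points $p_1,\dots,p_n$ is \emph{$w$-stable} if coincident points have total weight at most $1$ and $\omega_C(\sum w_ip_i)$ is ample. We write $\Mb_{g,w}$ for Hassett's coarse moduli space of such curves~\cite{Has}, and $M_{g,w}$ for the open set where $C$ is smooth. Weights equal to $1$ give the Deligne--Mumford space $\Mb_{g,n}$. Dual graphs of $w$-stable curves, with their vertex genera, their legs and positive edge lengths, form the tropical moduli space $\Mt_{g,w}$.

An index $i$ is \emph{heavy} if $w_i+w_j>1$ for all $j\ne i$. The vector $w$ is \emph{heavy/light} if the other indices, which are then called \emph{light}, have total weight at most $1$. For such weights in genus $0$, Cavalieri, Hampe, Markwig and Ranganathan~\cite{CHMR} embedded $M_{0,w}$ in a torus. They showed that its tropicalization is $\Mt_{0,w}$, and that its closure in the toric variety of this fan is $\Mb_{0,w}$. In~\cite[Remark 1.1]{CHMR} they asked whether $M_{g,w}$ and $\Mb_{g,w}$ are related in a similar way in higher genus.

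We show that they are. A torus will not do, since $M_{g,w}$ has no nonconstant units for $g\geq1$. However, the units in genus $0$ are generated by cross ratios, which are exponentials of periods of differentials of the third kind. This suggests replacing the torus by a space of periods, that is, by a mixed Shimura variety. Like a torus, such a variety has partial compactifications indexed by fans. We use the periods of the \emph{homology cover} $X\to C$, whose group is $H_1(C,\Z/3)$. They define a map
\[
\Phi\colon M_{g,w}\longrightarrow A=\Pi\backslash D,
\]
where $D$ is a mixed period domain and $\Pi$ is an explicit arithmetic group (Definition~\ref{def-A}). In genus $0$ the cover is trivial, $A$ is a torus, and $\Phi$ is the embedding by cross ratios. From now on, $g\ge1$.

Three questions arise.
\begin{enumerate}[(A)]
\item Does $\Mt_{g,w}$ come from a fan for $A$?
\item Do the limits of these periods determine a stable curve?
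\item For which $w$ is $\Mb_{g,w}$ the closure of $M_{g,w}$ in a toroidal space of periods?
\end{enumerate}
Our first result settles (A). It is Theorem~\ref{thm-fan} below.

\begin{customthm}{I}
Let $w$ be heavy/light. There is a $\Pi$-invariant fan $\Delta$ of unimodular cones for $A$ whose quotient by $\Pi$ is $\Mt_{g,w}$.
\end{customthm}

Let $A_\Delta$ be the toroidal partial compactification defined by $\Delta$. Its points are classes of nilpotent orbits, and the following Torelli theorem settles (B). A stronger form is Theorem~\ref{thm-torelli}.

\begin{customthm}{II}
Let $w$ be heavy/light. Two $w$-stable curves are isomorphic if and only if their homology covers define the same point of $A_\Delta$.
\end{customthm}

The next two results settle (C). They are Theorems~\ref{thm-main} and~\ref{thm-converse}.

\begin{customthm}{III}
Let $w$ be heavy/light. Then $\Phi\colon M_{g,w}\to A$ is a closed embedding, and the following hold.
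\begin{enumerate}[(T1)]
\item The tropicalization of $M_{g,w}$ in $A$ is $|\Delta|/\Pi=\Mt_{g,w}$.
\item The closure of $M_{g,w}$ in $A_\Delta$ is $\Mb_{g,w}$.
\item In the orbifold charts of $A_\Delta$, this closure is smooth and transverse to the strata. They cut out its stratification by dual graphs.
\end{enumerate}
\end{customthm}

No normalization is needed in (T2). For $n=0$, the space $A$ is a Siegel modular variety, and $\Mb_g$ is also the closure of $M_g$ in its second Voronoi and perfect cone compactifications (Corollary~\ref{cor-vor}).

\begin{customthm}{IV}
Suppose that $w$ is not heavy/light. If a map from a finite \'etale cover of the stack $\mathcal M_{g,w}$ to a neat mixed Shimura variety extends over Hassett's boundary, with values in a toroidal partial compactification, then the extension contracts a curve.
\end{customthm}

\subsection{Context and motivation}
Tropical compactifications were introduced by Tevelev~\cite{Tev} and developed by Hacking, Keel and Tevelev~\cite{HKT}. The basic modular example is $\Mb_{0,n}$, by~\cite{Tev} and Gibney and Maclagan~\cite{GM}, and~\cite{CHMR} extends it to heavy/light weights. In positive genus, Abramovich, Caporaso and Payne~\cite{ACP} and Ulirsch~\cite{Uli} identified the tropical moduli spaces with skeletons. Their construction starts from the compactification and produces the cone complex. Theorem III goes in the opposite direction. On the side of the ambient space, quotients of fans by arithmetic groups are studied as tropicalizations of locally symmetric varieties in~\cite{ABBCV}.

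The periods of $C$ itself do not suffice. Mumford and Namikawa extended the Torelli map to $\Mb_g$, but the extension has positive-dimensional fibres over curves with a separating node~\cite{Nam}. Caporaso and Viviani described the fibres of the tropical Torelli map~\cite{CV10}, and those of the Torelli map to Alexeev's space of stable pairs~\cite{CV11}; see also~\cite{APP}. In both settings, injectivity holds when the dual graph is sufficiently connected. These theorems are the closest precursors of ours, and the first step in the proof of Theorem~\ref{thm-trop} is the argument of~\cite{CV10}. Hain~\cite{Hain} proposed recovering the missing information from the Hodge theory of the fundamental group. The idea of using a homology cover to detect separating nodes is Looijenga's~\cite{Loo}.

Our starting point is that the mod $3$ homology cover of \emph{every} unmarked stable curve has a sufficiently connected dual graph. We then recover the markings and the rational tails, control all symmetries of the limiting periods, and prove an infinitesimal statement on each stratum. Checking an embedding stratum by stratum follows the strategy of~\cite{HKT,CHMR}.

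\begin{remark}
We work with complex spaces, and Theorem III concerns coarse moduli spaces. The lattice of $\Delta$ measures a nonseparating edge by one third of its length. Unlike~\cite{CHMR}, we make no assertion about balancing, since $\Delta$ need not be locally finite.
\end{remark}

\subsection{Outline}
Section~\ref{sec-trop} is combinatorial. After a study of the dual graphs of homology covers, it proves the tropical Torelli theorem. Section~\ref{sec-alg} begins by recalling toroidal spaces of periods, proves Theorems I, II and III, and ends with the case of $\Mb_g$. Section~\ref{sec-other} treats the remaining weights.

\section{Tropical moduli spaces of weighted curves}\label{sec-trop}

In Sections~\ref{sec-trop} and~\ref{sec-alg}, the vector $w$ is heavy/light. A set of markings then has weight greater than $1$ exactly when it has at least two elements, one of them heavy. We may therefore take the heavy weights to be $1$ and the light weights to be arbitrarily small. An \emph{edge} is always a bounded edge, and the \emph{half-edges} at a vertex include its legs.

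\subsection{Homology covers and their dual graphs}
Let $C$ be a $w$-stable curve with dual graph $\Gamma_C$. Topologically, $C$ arises from a closed surface $\Sigma$ by collapsing disjoint circles $c_e$, which cut $\Sigma$ into pieces $\Sigma_v$. Put $G=H_1(\Sigma,\Z/3)$. In the associated $G$-cover of $\Sigma$, collapse each circle over each $c_e$. This gives a nodal curve $X$ with $X/G=C$, the \emph{homology cover} of $C$. It is marked by the set $S$ of lifts of the markings, on which $G$ acts freely with quotient $[n]$. We give each lift the weight of its image, and then $X$ is stable.

A map between such objects is \emph{equivariant} if it intertwines the group actions through an isomorphism $\alpha$ of the groups. Up to equivariant isomorphism, $X$ depends only on $C$.

The action of $G$ on the dual graph $\Gamma_X$ has the following properties.
\begin{enumerate}[(G1)]
\item The stabilizer $G_x$ of a vertex over $v$ is the image of $H_1(\Sigma_v,\Z/3)$. The stabilizer of an edge over $e$ is generated by $c_e$. Its order $m_e$ is $1$ if $e$ is separating, and $3$ otherwise. Hence the stabilizers of the edges at $x$ generate a subgroup of index $3^{2g(v)}$ in $G_x$. For the intersection form, $G_x$ is isotropic if and only if $g(v)=0$, and $G_x\perp G_y$ whenever $x$ and $y$ have different images.
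\item A walk from $x$ to $\gamma x$ projects to a closed walk whose class in $H_1(\Gamma_C,\Z/3)$ is the image of $\gamma$. In particular, $G_x$ maps to zero in this group, and no closed walk projects to a simple cycle traversed once or twice.
\end{enumerate}

The \emph{core} of $\Gamma_C$ is the smallest connected subgraph containing all cycles and all vertices of positive genus. Let $K\subset\Gamma_X$ be its preimage, which is connected. The rest of $\Gamma_X$ consists of legs and of \emph{tails}, which are trees of rational vertices, each attached to $K$ by one edge. A tail maps isomorphically to its image, because it corresponds to a disc in $\Sigma$. Thus $G$ permutes the tails freely. By stability, every vertex of a tail has valence at least three, and lies on the path from some heavy leg to $K$. The vertex $r(a)$ at which the path from a leg $a$ reaches $K$ is the \emph{root} of $a$.

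If $K$ has an edge, then $\Gamma_C$ has a cycle or two vertices of positive genus. By (G1) and (G2), no vertex is then fixed by $G$. As $|G|$ is odd, we obtain:
\begin{enumerate}[(G1)]\setcounter{enumi}{2}
\item If $K$ has an edge, then $G$ preserves no edge, and no set of one or two points, of $K$.
\end{enumerate}
If $g=1$, then $K$ is a single vertex, or a cycle of at least three rational vertices, each of which is a root. If $g\ge2$, let $K_0$ be the dual graph of the homology cover of the unmarked stabilization of $C$. Then $K$ is obtained from $K_0$ by subdividing edges at roots.

\begin{ex}
Let $g=2$ and $n=0$. If $C$ consists of two elliptic curves meeting once, then $\Gamma_C$ has no cycles, while $\Gamma_X$ is the complete bipartite graph $K_{9,9}$. If $C$ is irreducible with one node, then $\Gamma_X$ is a triangle with nine parallel edges on each side.
\end{ex}

\begin{prop}\label{prop-conn}
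Let $g\ge2$, and suppose that $K_0$ has an edge. Then $K_0$ has no loops, and it is either $3$-connected or a triangle with at least two edges on each side. In particular, it is $3$-edge-connected. No two edges at a rational vertex of $K_0$ are parallel.
\end{prop}

\begin{proof}
We may assume that $n=0$, so that $K_0=\Gamma_X$. By (G2) there are no loops, and parallel edges at a vertex lie over the same half-edge of $\Gamma_C$.

If $\Gamma_C$ is one vertex with one loop, then $K_0$ is a triangle with $3^{2g-2}$ edges on each side. In every other case, each vertex $x$ has at least three distinct neighbours. This is clear if its image has valence at least three. If not, the image has positive genus, and $x$ has a neighbour $y$ with a different image. Then $G_x\not\subset G_y$ by (G1), so the $G_x$-orbit of $y$ has at least three elements.

Suppose that the smallest separating set of vertices has size $\kappa\le2$. Among all components of complements of separating sets of size $\kappa$, choose one, $W$, with the fewest vertices. Let $T$ be the corresponding separating set. We have just seen that $|W|\ge2$. Mader's theorem on atoms~\cite{Mad} states that if $W$ meets a separating set of size $\kappa$, then $|W|\le\kappa/2$. So $W$ is disjoint from all translates of $T$. It follows that $W$ and $T$ have disjoint images in $\Gamma_C$, and that each translate of $W$ is equal to $W$ or disjoint from it.

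The stabilizer $G_W$ preserves $T$ and has odd order, so $G_W\subset G_y$ for $y\in T$. For $x\in W$ we get $G_x\subset G_W\subset G_y$, so the image of $x$ has genus $0$ by (G1). Let $\overline W$ be the subgraph of $\Gamma_C$ induced on the image of $W$. A simple cycle in $\overline W$ would lift to a path in $W$ from some $x$ to some $\gamma x$. Then $\gamma\in G_W\subset G_y$, contradicting (G2). So $\overline W$ is a tree of rational vertices, and by stability at least three edges leave it. Lift the tree to $W$, together with these edges. The lifted edges end in $T$, so two of them end at the same vertex. This gives a closed walk which projects to a simple cycle, again contradicting (G2). Hence $K_0$ is $3$-connected.

Finally, let $x$ be rational. The elementary abelian $3$-group $G_x$ acts faithfully on $\P^1$, so it has order at most $3$. Two parallel edges from $x$ to $y$ differ by some $\gamma\ne1$ in $G_x\cap G_y$, and so they have trivial stabilizers. Their image is therefore separating. The two sides of the separating circle split $G$ into summands containing $G_x$ and $G_y$ respectively, which is a contradiction.
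\end{proof}

\subsection{Tropical curves as bilinear forms}
Let $L$ be the lattice of \emph{flows} on $\Gamma_X$, that is, of integral $1$-chains on the edges and legs whose boundary vanishes at every vertex. Cycles, and paths from one leg to another, are flows. There is an exact sequence
\[
0\to L_0=H_1(K,\Z)\to L\to Y\to0,\qquad Y=\Big\{y\in\Z^S:\sum y_a=0\Big\}.
\]
An oriented edge or a leg $e$ defines a coordinate $e^*\in L^*$.

\begin{defn}
Let $U\subset Y^*\otimes Y^*\subset L^*\otimes L^*$ be the saturation of the lattice spanned by the forms $a^*\otimes b^*$, where $a,b\in S$ are equal or both light. A pair of flows is \emph{allowed} if the two flows have no leg in common and at most one of them uses a light leg. Every form in $U$ vanishes on every allowed pair.
\end{defn}

Division by $U$ plays the role of the projection $\mathrm{pr}_w$ of~\cite{CHMR}. Given a tropical curve with graph $\Gamma_C$, metrize $\Gamma_X$ by giving each edge over $e$ the length of $e$ divided by $m_e$. With these lengths $\ell_e$, put
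\[
Q=\sum_{e\in E(\Gamma_X)}\ell_e\,e^*\otimes e^*.
\]
The main result of this section is that $Q$ modulo $U$ determines the tropical curve, in a way that accounts for all symmetries. Primes indicate the data attached to a second curve.

\begin{theorem}\label{thm-trop}
Consider two points of $\Mt_{g,w}$. Let $\beta\colon S\to S'$ be a bijection over $[n]$. Let $u_1,u_2\colon L\to L'$ be isomorphisms which induce $\beta$ on $Y$ and have the same restriction $u_0\colon L_0\to L_0'$. Suppose that $\beta$ and the reduction of $u_0$ modulo $3$ are equivariant for one isomorphism $\alpha\colon G\to G'$, and that
\begin{equation}\label{eq-hyp}
Q'(u_1\,\cdot\,,u_2\,\cdot\,)-Q\in U_\R.
\end{equation}
Then $\beta$ extends to an $\alpha$-equivariant isometry $f\colon\Gamma_X\to\Gamma_{X'}$ with $u_1=u_2=\pm f_*$, where the sign is $+$ if $n>0$. Moreover, $f$ descends to an isomorphism of the two tropical curves.
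\end{theorem}

We first establish two lemmas.

\begin{lemma}\label{lem-unimod}
The forms $e^*\otimes e^*$, for $e\in E(\Gamma_X)$, are part of a basis of $(L^*\otimes L^*)/U$.
\end{lemma}

\begin{proof}
It suffices to show that the vectors $\sum_e e^*(\varphi)e^*(\psi)\,e$, for allowed pairs $(\varphi,\psi)$, span $\Z^{E(\Gamma_X)}$.

Consider first the edges of $K$. If $g=1$, pair the cycle with a path between legs rooted at the two ends of an edge. If $g\ge2$, take an edge of $K_0$ from $x$ to $y$, subdivided in this order into $e_1,\dots,e_k$. Its complement in $K$ is $2$-edge-connected. So there are two cycles with no other edges in common, and they give $\pm(e_1+\dots+e_k)$. For $j<k$, let $a$ be a leg rooted at the end of $e_j$, and use (G3) to choose $\gamma$ moving our edge of $K_0$. By Menger's theorem, the complement contains edge-disjoint paths from $x$ to $y$ and from $x$ to $r(\gamma a)$. They yield a cycle and a path from $a$ to $\gamma a$, which give $\pm(e_1+\dots+e_j)$.

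Now let $e$ be an edge outside $K$, and let $v$ be its end away from $K$. Choose a heavy leg $a$ and a leg $b$ whose paths to $K$ first meet at $v$. Let $1,\gamma,\gamma'\in G$ be distinct. Paths from $a$ to $\gamma a$ and from $b$ to $\gamma'a$ form an allowed pair. It gives $e$ plus a combination of edges lying in $K$ or between $e$ and $K$. We conclude by induction on the distance from $K$.
\end{proof}

Suppose that $g\ge2$ and that $K$ has an edge. A \emph{bundle} is the union of all closed edges of $K_0$ joining two given vertices. Distinct bundles meet in at most a vertex. Recall that two divisors on a metric graph are linearly equivalent if they differ by the divisor of a piecewise linear function with integer slopes.

\begin{lemma}\label{lem-bundle}
Let $E\ne E'$ be linearly equivalent effective divisors of degree two on $K$. Then $E$ and $E'$ lie in a common bundle, and at least one of them lies in the interior of an edge of $K_0$.
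\end{lemma}

\begin{proof}
Write $E-E'=\operatorname{div}F$, with the convention that maxima of $F$ contribute to $E$. For generic $t$, the absolute values of the slopes of $F$ along $\{F=t\}$ add up to the degree of $E-E'$ on $\{F>t\}$. So the level set has at most two points, and it cannot separate two vertices of the $3$-edge-connected graph $K_0$. We may thus assume that $F$ vanishes at all vertices of $K_0$.

If $F$ takes a positive value on an edge of $K_0$, its maximum there shows that $E$ lies in the interior of that edge. The same holds for negative values and $E'$. So $F$ is supported on one or two edges, and in the first case we are done. In the second case, $E$ and $E'$ lie in the interiors of different edges $e$ and $e'$. Then $F$ is concave on $e$, so it has nonzero slope at both ends. As $\operatorname{div}F$ vanishes at the vertices, both ends of $e$ are ends of $e'$.
\end{proof}

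\begin{proof}[Proof of Theorem~\ref{thm-trop}]
Forms in $U$ vanish when either argument lies in $L_0$. Hence $u_0$ is an isometry of positive definite lattices. Reduction modulo $3$ is injective on finite groups of integral matrices, so $u_0$ itself is $\alpha$-equivariant. If $L_0=0$, then $K$ and $K'$ are single vertices, and we pass to Step 3.

\emph{Step 1: the cores.} Let $g\ge2$. In this step, $e$ ranges over the edges of $K_0$. The functionals $e^*$ on $L_0$ are primitive and pairwise nonproportional, by $3$-edge-connectivity. Let $h$ be the piecewise linear function on $\R$ which interpolates $k\mapsto k^2$ on $\Z$. The function $\sum\ell_e\,h\circ e^*$ on $L_0\otimes\R$ is convex, and agrees with the quadratic form $Q$ on $L_0$. Its domains of linearity are cut out by the hyperplanes $e^*\in\Z$, and they are lattice polytopes by total unimodularity. It is therefore the convex envelope of $Q|_{L_0}$.

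Thus $u_0$ matches the functionals $\pm e^*$ of the two graphs. It also matches the lengths, which are determined by the bending of this function along the hyperplanes. We obtain a length-preserving bijection of edges which preserves cycles. By Whitney's theorem~\cite{Whi}, such a bijection between loopless $3$-connected graphs comes from an isomorphism. The same is clear for triangles with multiple sides. By Proposition~\ref{prop-conn}, we get an isometry $f\colon K\to K'$.

The maps $f_*$ and $u_0$ differ by a sign on each edge. These signs are constant along each simple cycle, and any two edges lie on such a cycle. So $u_0=\varepsilon f_*$ with $\varepsilon=\pm1$. An isometry of $K$ is determined by its action on $L_0$, so $f$ is equivariant.

\emph{Step 2: the roots.} Suppose that $n>0$. If $\varphi$ is a path from $a$ to $b$, then the functional $Q(\varphi,\cdot)$ on $L_0$, taken modulo $Q(L_0,\cdot)$, is the Abel--Jacobi image of $r(b)-r(a)$. This image determines the linear equivalence class~\cite{MZ}. Identifying $K$ with $K'$ by $f$, we deduce from~\eqref{eq-hyp} that
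\begin{equation}\label{eq-AJ}
r'(\beta b)-r'(\beta a)\sim\varepsilon\,\big(r(b)-r(a)\big).
\end{equation}
Fix $a$, put $x=r(a)$ and $x'=r'(\beta a)$, and take $b=\gamma a$.

Suppose that $\varepsilon=-1$. Then $E=x+x'$ is equivalent to all its translates, and by (G3) it is not equal to all of them. By Lemma~\ref{lem-bundle}, it lies in a unique bundle, and this bundle contains every $\gamma E$. The bundle is then $G$-invariant, contradicting (G3). So $\varepsilon=1$, and $x'+\gamma x\sim x+\gamma x'$.

Suppose that $x\ne x'$. For each $\gamma$, either these two divisors are equal and $\gamma$ fixes $x$ and $x'$, or the four points lie in one bundle. The second case occurs, by (G3). The unique bundle containing $x$ and $x'$ is then $G$-invariant, which is again a contradiction. Hence $f(r(a))=r'(\beta a)$ for all $a$.

If $g=1$, the cores are circles of equal length. Choose the isometry $f$ which induces $u_0$ and matches one pair of roots. Then~\eqref{eq-AJ} holds with $\varepsilon=1$. The Abel--Jacobi map of a circle is injective, so $f$ matches all roots. There are at least three of them, so $f$ is equivariant.

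\emph{Step 3: the tails.} We may assume that $n>0$. A flow is determined by its values on the legs and on $K$, so $f$ and $\beta$ identify $L$ with $L'$. Under this identification, $u_i-\mathrm{id}$ takes values in $L_0$, and by~\eqref{eq-hyp} these values are orthogonal to $L_0$. Hence $u_1=u_2=\mathrm{id}$.

If there is no heavy leg, there are no tails. Otherwise, identify $S$ with $S'$ by $\beta$. Let $(a|b)$ be the total length of the edges common to the paths from $a$ and $b$ to $K$. The edges outside $K$ contribute $\sum_{a,b}(a|b)\,a^*\otimes b^*$ to $Q$. A bilinear form on $\R^S$ vanishes on $Y\times Y$ exactly when its matrix has the shape $(s_a+t_b)$. After symmetrizing, \eqref{eq-hyp} gives numbers $t_a$ such that
\[
(a|b)'-(a|b)=t_a+t_b\qquad\text{whenever $a\neq b$ are not both light.}
\]
Distinct lifts of a marking never share a tail. For heavy $a$, we get $t_{\gamma a}+t_{\gamma'a}=0$ whenever $\gamma\ne\gamma'$, and so $t_a=0$. If $b$ is light, then among the $|G|\ge9$ lifts of a heavy marking there is one which shares a tail with $b$ in neither graph. Thus $t_b=0$ as well.

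So $(a|b)=(a|b)'$ for heavy $a$ and all $b\ne a$. These numbers determine the tails, which are covered by the paths from heavy legs to $K$. Indeed, the path of $a$ has length $\max_{b\ne a}(a|b)$, and two such paths share a segment of length $(a|a')$. A light leg $b$ is attached at distance $\max_a(a|b)$ from $K$, on the path of a heavy leg attaining the maximum, or at $r(b)$ if the maximum is zero. Hence $f$ extends to $\Gamma_X$ compatibly with $\beta$. The extension is unique, and therefore equivariant.

\emph{Step 4: descent.} The equivariant isometry $f$ induces an isomorphism $\Gamma_C\to\Gamma_{C'}$. By (G1), the stabilizers determine the numbers $m_e$ and the genera of the vertices. So lengths and genera are preserved.
\end{proof}

\section{Tropicalizing spaces of weighted stable curves}\label{sec-alg}

\subsection{Toroidal spaces of periods}
Fix a smooth reference curve with distinct markings and a nonzero tangent vector at each marking. Let $X_*$ be its homology cover, with the lifted tangent vectors. Let $V$ be the first integral homology of $X_*\setminus S$, relative to these tangential base points. It carries a mixed Hodge structure whose graded pieces, in weights $-2$, $-1$ and $0$, are
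\[
Y^*,\qquad H=H_1(X_*,\Z),\qquad Y.
\]
Its periods are the integrals of the sections of $\omega_{X_*}(S)$, regularized at the markings by the tangent vectors. Let $\widehat D$ be the space of all mixed Hodge structures on $V$ with the same weight filtration and Hodge numbers, for which the intersection form polarizes $H$. A bilinear form $\nu$ on $Y$ gives an endomorphism $V\to Y\to Y^*\to V$, and acts on $\widehat D$ by $1+\nu$.

The group $G$ embeds in $\Sp(H/3H)\times\Sym(S)$. It is faithful on the first factor if $g\ge2$, and on the second if $g=1$.

\begin{defn}\label{def-A}
Put $D=\widehat D/U_\C$. Consider the filtered automorphisms of $V$ which are symplectic on $H$ and act on $Y$ and $Y^*$ through one permutation of $S$ over $[n]$. Let $\Pi$ be the group, taken modulo $U$, of those whose image in $\Sp(H/3H)\times\Sym(S)$ normalizes $G$. Put $A=\Pi\backslash D$.
\end{defn}

Up to a finite quotient, $A$ is a connected mixed Shimura variety: a torus bundle over an abelian scheme over a Siegel modular variety. Let $C$ be smooth with distinct markings. After a choice of tangent vectors, an orientation-preserving diffeomorphism with the reference curve lifts to the covers, and gives a point of $\widehat D$. Other choices change this point by $\Pi$ and $U_\C$. This defines $\Phi(C)\in A$. We extend $\Phi$ to all curves below.

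We now recall the toroidal construction. Let $I_0\subset H$ be a primitive isotropic sublattice. Write $I\subset I^\perp$ for the preimages of $I_0\subset I_0^\perp$ in $W_{-1}V$. In a basis adapted to $I\subset I^\perp\subset V$, a point of $\widehat D$ has a normalized period matrix
\[
\Omega=\begin{pmatrix}\tau&z^\dagger\\ z&x\end{pmatrix},\qquad x\in\Hom(V/I^\perp,I)_\C,
\]
where $\tau$ lies in the Siegel space of $I^\perp/I$. Let $N_I\subset\Hom(V/I^\perp,I)/U$ consist of the maps which induce a symmetric form on $H/I_0^\perp=I_0^*$. These act by translating $x$. Put $D_I=N_{I,\C}\cdot D$.

A strictly convex rational polyhedral cone in $N_{I,\R}$ \emph{belongs to $I$} if its interior points are positive definite on $H/I_0^\perp$. Such a point determines $I$. By a \emph{fan} for $A$ we mean a $\Pi$-invariant set $\Delta$ of cones in $(\End V/U)_\R$, each belonging to some $I$. We require that $\Delta$ be closed under taking faces, have finitely many orbits, and consist of cones with disjoint relative interiors.

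For $\sigma\in\Delta$ belonging to $I$, write $\C\sigma$ for its complex span and $N_\sigma$ for the lattice of translations in $\Pi$ lying in that span. The torus $\C\sigma/N_\sigma$ acts freely on $D_I/N_\sigma$. Let $D_\sigma$ be the associated bundle whose fibre is the affine toric variety of $\sigma$. Its closed stratum is $D_I/\C\sigma$.

We use the following facts from~\cite[Chapter III]{AMRT} and, in the mixed case, from~\cite[Chapters 6 and 7]{Pink}; see~\cite{KNU} for the language of nilpotent orbits. A fan defines a normal Hausdorff complex space $A_\Delta$, containing $A$ as a dense open set, such that:
\begin{enumerate}[(P1)]
\item The points of $A_\Delta$ are the $\Pi$-orbits of pairs $(\sigma,Z)$ with $\sigma\in\Delta$ and $Z\in D_I/\C\sigma$.
\item Near such a point, $A_\Delta$ is the quotient of a neighbourhood of $Z$ in $D_\sigma$ by the finite group $\operatorname{Stab}_\Pi(\sigma,Z)/N_\sigma$.
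\end{enumerate}
These statements pass from a normal subgroup of finite index to $\Pi$ by taking a finite quotient, so the permutations of $S$ cause no difficulty.

\begin{remark}\label{rem-unip}
Consider an automorphism of $V$ which is the identity on $I$, $I^\perp/I$ and $V/I^\perp$. Its blocks $V/I^\perp\to I^\perp/I$ and $I^\perp/I\to I$ add to $z$, and to the transpose of $z^\dagger$, matrices of the form $m+m'\tau$ with $m,m'$ integral. As $\operatorname{Im}\tau>0$, such a matrix vanishes only if $m=m'=0$. So if the automorphism preserves $z$ and $z^\dagger$, it is an integral translation of $x$.
\end{remark}

\subsection{Geometric tropicalization for spaces of weighted stable curves}

\subsubsection{The fan and the extended period map}
Let $C$ be $w$-stable, with homology cover $X$. Let $B$ be the fixed locus of $G$ in the universal deformation space of the marked curve $X$. We recall its structure from the deformation theory of admissible covers~\cite{ACV}. It is smooth. It has a coordinate $s_e$ for each edge of $\Gamma_C$, which smooths all nodes over $e$, and further coordinates along $B_0=\{s=0\}$. Division by $G$ maps $B$ onto the deformation space of $C$, with smoothing parameters $s_e^{m_e}$. A neighbourhood of $[C]$ in $\Mb_{g,w}$ is the quotient of $B$ by a finite group.

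Identify the homology of a general fibre over $B$ with $V$, as above. The vanishing cycles and the loops around the markings span a sublattice $I$, and
\[
I=L^*,\qquad I^\perp/I=\bigoplus_v H_1(X_v,\Z),\qquad V/I^\perp=L,
\]
where the $X_v$ are the components of $X$. For an edge $e$ of $\Gamma_C$, put
\[
q_e=\sum_{\tilde e\mapsto e}\tilde e^*\otimes\tilde e^*\in N_I.
\]
By the Picard--Lefschetz formula, $q_e$ is the monodromy around $s_e=0$. It commutes with $G$, and so lies in $\Pi$. Let $\sigma_C$ be the cone spanned by the $q_e$. It belongs to $I$, and its interior points are the forms $Q$ of Section~\ref{sec-trop}. Let $\Delta$ be the set of $\Pi$-translates of the cones $\sigma_C$.

\begin{theorem}\label{thm-fan}
The set $\Delta$ is a fan, the $q_e$ form a basis of $N_{\sigma_C}$, and sending a tropical curve to $Q$ identifies $\Mt_{g,w}$ with $|\Delta|/\Pi$.
\end{theorem}

\begin{proof}
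The assertion on the $q_e$ follows from Lemma~\ref{lem-unimod}. The faces of $\sigma_C$ are the cones of the partial smoothings of $C$. An isomorphism of dual graphs is induced by an orientation-preserving diffeomorphism of marked surfaces, which lifts to the covers. Hence isomorphic tropical curves give $\Pi$-equivalent points, and there are finitely many orbits of cones.

Conversely, suppose that $\theta\in\Pi$ carries an interior point $Q$ of $\sigma_C$ to an interior point $Q'$ of $\sigma_{C'}$. Then $\theta I=I'$. Let $u_1$ be the map induced by $\theta$ on $V/I^\perp$, and let $u_2$ be the inverse transpose of $\theta|_I$. They agree on $L_0$, because $\theta$ is symplectic on $H$. The other hypotheses of Theorem~\ref{thm-trop} hold by the definition of $\Pi$. So the tropical curves are isomorphic. Moreover, $\theta$ matches the generators $q_e$ of the two cones, and thus $\theta\sigma_C=\sigma_{C'}$.
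\end{proof}

The half-edges at $v$ label the \emph{special points} of $X_v$. A flow restricts to a divisor of degree zero on these points. This defines a homomorphism $c_v\colon L\to J(X_v)$. The next statement is the classical description of degenerating periods; compare~\cite[Chapter III]{Fay} and~\cite{ABBF}. We include the argument to account for colliding markings.

\begin{prop}\label{prop-periods}
Over $B$, and modulo $U_\C$, the period matrix is
\begin{equation}\label{eq-periods}
\Omega=\Omega^0+\frac1{2\pi i}\sum_e\log(s_e)\,q_e,
\end{equation}
where $\Omega^0\colon B\to D_I$ is holomorphic. On $B_0$, the blocks of $\Omega^0$ are as follows.
\begin{enumerate}[(a)]
\item The blocks $\tau$ and $z$ are the periods of the principally polarized variety $\prod J(X_v)$ and of the homomorphisms $c_v$. The block $z^\dagger$ is the transpose of $z$.
\item Let $(\varphi,\psi)$ be an allowed pair of simple paths or cycles which meet only at one rational vertex $v$. Then $\exp(2\pi i\,x(\varphi,\psi))$ is a cross ratio of the four special points of $X_v$ which they use.
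\end{enumerate}
\end{prop}

\begin{proof}
Cut each $X_v$ along a symplectic basis, and lift flows to $V$ by paths which avoid the cuts. The normalized differentials are the sections of the relative $\omega(S)$ with prescribed periods on $I$ and on the $A$-cycles of the components. They exist uniquely on every fibre, with residues added when markings coincide, and they vary holomorphically over $B$.

Let $\eta_\psi$ be the differential with periods $\psi\in L=I^*$ on $I$ and vanishing $A$-periods. In the neck of an edge $\tilde e$ over $e$, the Laurent expansion shows that its integral over $\varphi$ is $\tilde e^*(\varphi)\tilde e^*(\psi)\log(s_e)/2\pi i$ plus a holomorphic function. Near the markings, the singular terms are $a^*(\varphi)b^*(\psi)\log(p_a-p_b)/2\pi i$, for markings $a,b$ which coincide on $X$, together with the regularized terms for $a=b$. These lie in $U_\C$. All other contributions are holomorphic, which proves~\eqref{eq-periods}.

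On $B_0$, the integrals are computed on the components. This gives (a), by Riemann's reciprocity law. The differential $\eta_\psi$ vanishes on every component which $\psi$ does not visit. So only $X_v$ contributes in (b), and its contribution is the logarithm of a cross ratio, divided by $2\pi i$.
\end{proof}

Let $Z_C$ be the class of $\Omega^0(0)$ modulo $\C\sigma_C$. By~\eqref{eq-periods}, we obtain a holomorphic map $B\to D_{\sigma_C}$ sending $0$ to $Z_C$. On a dense open set, the composite to $A_\Delta$ is $\Phi$. By continuity it descends to the finite quotient of $B$, and the local maps glue to
\[
\overline\Phi\colon\Mb_{g,w}\to A_\Delta,\qquad [C]\mapsto(\sigma_C,Z_C).
\]
The preimage of $A$ is $M_{g,w}$, since $\sigma_C=0$ only when $C$ is smooth. Note that the quantities in (a) and (b) are unchanged when $\Omega^0$ is translated by $U_\C$ or by a multiple of any $\tilde e^*\otimes\tilde e^*$.

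\subsubsection{Recovering the components}

\begin{lemma}\label{lem-rational}
Let $v$ be a rational vertex of $\Gamma_X$. The cross ratios of Proposition~\ref{prop-periods}(b) determine $X_v$ with its special points, and their differentials span the cotangent space of its deformation space.
\end{lemma}

\begin{proof}
Suppose first that $v$ lies in a tail, or has valence two in $K$. In the first case, let $\varphi$ be a path through $v$ from a heavy leg $a$ to a translate of $a$. In the second case, let $\varphi$ be a cycle through $v$. Place the two special points used by $\varphi$ at $0$ and $\infty$. Every other half-edge at $v$ leads away from $K$. Any two of them lie on a path $\psi$ between legs which meets $\varphi$ only at $v$, and $(\varphi,\psi)$ is allowed. We obtain all ratios of the remaining special points in $\C^*$, as required.

Otherwise $g\ge2$, and $v$ is a vertex of $K_0$. By Proposition~\ref{prop-conn}, its edges in $K_0$ lead to distinct neighbours, and $K_0-v$ is $2$-connected. Fix three of these edges, with ends $y_1,y_2,y_3$. It suffices to obtain, for each further special point, one cross ratio with the three corresponding nodes.

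For a fourth edge of $K_0$, with end $y_4$, Menger's theorem gives two disjoint paths in $K_0-v$ from $\{y_1,y_2\}$ to $\{y_3,y_4\}$. They close up to two cycles which meet only at $v$. Any other half-edge leads to a leg $a$ with root $v$. Choose $\gamma$ with $\gamma v\ne v$, and renumber so that $y_3\ne\gamma v$. There are two disjoint paths, possibly of length zero, from $\{y_1,y_2\}$ to $\{y_3,\gamma v\}$ in $K_0-v$. They give a cycle and a path from $a$ to $\gamma a$ which meet only at $v$.
\end{proof}

\begin{lemma}\label{lem-positive}
Let $R$ be a smooth curve of positive genus with points $p_i$, at least three of which are distinct.
\begin{enumerate}[(a)]
\item Let $(R',p_i')$ be another pointed smooth curve. Every polarized isomorphism $j\colon J(R)\to J(R')$ with $j(p_i-p_k)=p_i'-p_k'$ for all $i,k$ is induced by an isomorphism of pointed curves.
\item A first order deformation of $(R,p_i)$ which is trivial on $J(R)$ and on the classes $p_i-p_k$ is trivial.
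\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are clear in genus $1$, so let the genus be at least $2$.

(a) By the classical Torelli theorem, we may assume that $R'=R$ and $j=\pm1$, with $j=1$ if $R$ is hyperelliptic. If $j=-1$, the divisors $p_i+p_i'$ are all equivalent, and hence equal. This is impossible, because three of the $p_i$ are distinct. So $j=1$, and $p_i'+p_k\sim p_k'+p_i$. If $p_i'\ne p_i$, these divisors are different whenever $p_k\ne p_i$. Then $R$ is hyperelliptic, and every such $p_k$ is conjugate to $p_i'$. This is again impossible.

(b) The Abel--Jacobi map is an immersion, so we may discard all but three distinct points. Let $E$ be their sum. The claim is dual to the surjectivity of
\[
H^0(\omega_R)\otimes H^0(\omega_R(E))\to H^0(\omega_R^2(E)).
\]
If $R$ is hyperelliptic, then $\omega_R$ is a power of the line bundle $\mathcal H$ of the pencil of degree two. By the base point free pencil trick, $H^0(\mathcal H)\otimes H^0(\mathcal L)\to H^0(\mathcal H\otimes\mathcal L)$ is surjective when $\deg\mathcal L\ge2g(R)+1$. Apply this repeatedly, starting from $\mathcal L=\omega_R(E)$.

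If $R$ is not hyperelliptic, the image contains $H^0(\omega_R^2)$, by Noether's theorem. A functional vanishing on the image is then a combination of the three polar coefficients, with weights $t_i$. The residues of sections of $\omega_R(E)$ are arbitrary triples with sum zero. So $t_i\eta(p_i)$ is independent of $i$, for every $\eta\in H^0(\omega_R)$. The canonical map separates points, so all $t_i$ vanish.
\end{proof}

\begin{remark}\label{rem-diff}
Exclude the case in which $n=0$ and $C$ is smooth. Then every component $X_v$ of positive genus has three distinct special points. This follows from Proposition~\ref{prop-conn} if $K$ has an edge, and from the free action of $G$ otherwise.

Moreover, every divisor of degree zero on the half-edges at $v$ is the restriction of a flow. Indeed, two half-edges in $K$ lie on a cycle, and two half-edges outside $K$ lie on a path between legs. If both kinds occur, take a leg $a$ with root $v$ and an element $\gamma$ with $\gamma v\ne v$. A path from $a$ to $\gamma a$ then uses one half-edge of each kind. Thus $c_v$ records all the classes $p_i-p_k$ of Lemma~\ref{lem-positive}.
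\end{remark}

\subsubsection{The Torelli theorem and the embedding}
An equivariant isomorphism $F\colon X\to X'$, respecting the markings over $[n]$, identifies $B$ with $B'$. It therefore identifies the homology of nearby fibres up to monodromy. This gives an element $F_*\in\Pi$, which is well defined up to $N_{\sigma_C}$.

\begin{theorem}\label{thm-torelli}
Suppose that $\theta\in\Pi$ carries $(\sigma_C,Z_C)$ to $(\sigma_{C'},Z_{C'})$. Then there is an equivariant isomorphism $F\colon X\to X'$, respecting the markings over $[n]$, such that $\theta\in\pm F_*N_{\sigma_C}$. The sign is $+$ if $n>0$. In particular, $C\cong C'$.
\end{theorem}

\begin{proof}
If $n=0$, then $-1\in\Pi$ acts trivially on cones and periods, so we may change the sign of $\theta$. As in the proof of Theorem~\ref{thm-fan}, we may then assume that $\theta$ acts on $I$ and $V/I^\perp$ through an equivariant isomorphism of dual graphs. We use it to identify $\Gamma_X$ with $\Gamma_{X'}$.

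By Proposition~\ref{prop-periods}(a), $\theta$ induces a polarized isomorphism
\[
j\colon\prod J(X_v)\to\prod J(X_v')
\]
which carries $(c_v)$ to $(c'_v)$. The decomposition of a principally polarized abelian variety into indecomposable factors is unique. So $j$ maps each nonzero $J(X_v)$ onto some $J(X'_{v'})$. If $v'\ne v$, then $g\ge2$ and both are vertices of $K_0$. By Proposition~\ref{prop-conn}, there is a simple cycle $\varphi$ through $v$ which avoids $v'$. Then $c'_{v'}(\varphi)=0$, whereas $c_v(\varphi)$ is the nonzero class of a difference of two distinct points. Hence $v'=v$.

Lemma~\ref{lem-positive}(a) and Remark~\ref{rem-diff} now give isomorphisms $F_v\colon X_v\to X_v'$, for the components of positive genus, which induce $j$ and match the special points. If $n=0$ and $C$ is smooth, we use the classical Torelli theorem instead, changing the sign of $\theta$ if necessary.

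Choose the cuts and paths on these components of $X'$ by transporting those of $X$ through the $F_v$. In the resulting bases, the blocks $\tau,z,z^\dagger$ of the two curves coincide, and $\theta$ is the identity on the three graded pieces. By Remark~\ref{rem-unip}, it acts by an integral translation of $x$. So the cross ratios of Proposition~\ref{prop-periods}(b) coincide as well. Lemma~\ref{lem-rational} provides $F_v$ for the rational components. The maps $F_v$ glue to an isomorphism $F\colon X\to X'$.

Let $\alpha$ be the isomorphism of deck groups induced by $\theta$. For $\gamma\in G$, the automorphism $\alpha(\gamma)^{-1}F\gamma F^{-1}$ is trivial on the dual graph and on each $H_1(X_v',\Z/3)$. It has finite order, so it is trivial on each $H_1(X_v',\Z)$. As it also fixes the special points, it is the identity. Thus $F$ is equivariant, and it descends to $C\cong C'$.

Finally, $F_*^{-1}\theta$ fixes $Z_C$ and is the identity on the three graded pieces. By Remark~\ref{rem-unip}, it is a translation. Since it fixes $Z_C$, it lies in $\C\sigma_C$, and hence in $N_{\sigma_C}$.
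\end{proof}

To define the tropicalization, take a holomorphic arc in $\Mb_{g,w}$ which lies in $M_{g,w}$ away from the origin. By~\eqref{eq-periods}, its period matrix is $\nu\log(t)/2\pi i+O(1)$ for a rational $\nu$, which is well defined modulo $\Pi$. The \emph{tropicalization} of $M_{g,w}$ in $A$ is obtained by closing up the set of these classes, cone by cone. For a torus, $\nu$ is the usual vector of valuations.

\begin{theorem}\label{thm-main}
The map $\overline\Phi\colon\Mb_{g,w}\to A_\Delta$ is a closed embedding, and statements \textup{(T1)--(T3)} of Theorem III hold.
\end{theorem}

\begin{proof}
The source is compact, and $\overline\Phi$ is injective by Theorem~\ref{thm-torelli}. It remains to prove surjectivity on local rings. Fix $C$, and write $\sigma=\sigma_C$.

We claim that $B\to D_\sigma$ is an immersion at $0$. The $q_e$ form a basis of $N_\sigma$, so $D_\sigma$ is smooth, with one boundary divisor for each $e$. By~\eqref{eq-periods}, an equation of this divisor pulls back to $s_e$ times a unit. So a vector in the kernel of the differential is tangent to $B_0$. It is a first order deformation of the components $X_v$ with their special points, which is trivial on the quantities in Proposition~\ref{prop-periods}(a) and (b). It vanishes by Lemmas~\ref{lem-rational} and~\ref{lem-positive}(b), unless $n=0$ and $C$ is smooth.

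In that case it vanishes by Noether's theorem, because $X$ is not hyperelliptic. Indeed, a hyperelliptic involution is central, so $G\cong(\Z/3)^{2g}$ would act faithfully on $\P^1$. This proves the claim, and we regard $B$ as a germ of a submanifold of $D_\sigma$.

Let $\theta$ stabilize $(\sigma,Z_C)$. By Theorem~\ref{thm-torelli}, it acts on $D_\sigma$ as $F_*$, for an equivariant automorphism $F$ of $X$. This automorphism acts on $B$ compatibly with periods. So the finite group in (P2) preserves the germ $B$. The map $B\to\Mb_{g,w}$ is invariant under this group, because $\overline\Phi$ is injective.

Now take a germ of a holomorphic function on $\Mb_{g,w}$ at $[C]$. Pull it back to $B$, extend it to $D_\sigma$, and average over the finite group. Averaging does not change its restriction to $B$. By (P2), the result is a function on $A_\Delta$ which pulls back to the given one. Hence $\overline\Phi$ is a closed embedding.

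Its image is the closure of $\Phi(M_{g,w})$, which proves (T2). The preimage of this closure in the chart $D_\sigma$ is $B$, where the boundary equations restrict to the coordinates $s_e$ up to units. Together with Theorem~\ref{thm-fan}, this proves (T3). An arc through $[C]$ lifts to $B$ after a base change, and~\eqref{eq-periods} gives $\nu=\sum\operatorname{ord}_t(s_e)\,q_e$. Every rational interior point of $\sigma$ arises in this way, which proves (T1).
\end{proof}

\subsection{Extended example: the Deligne--Mumford space}
Let $n=0$ and $g\ge2$. The cover has genus $h=3^{2g}(g-1)+1$, and $D$ is the Siegel space of degree $h$. The group $\Pi\subset\Sp_{2h}(\Z)$ is the preimage of the normalizer of $G$ in $\Sp_{2h}(\Z/3)$. In this case we can use classical compactifications in place of $A_\Delta$.

\begin{corollary}\label{cor-vor}
The closure of $M_g$ in the second Voronoi compactification of $\Pi\backslash D$ is $\Mb_g$. The same holds for the perfect cone compactification.
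\end{corollary}

\begin{proof}
Let $\widehat\sigma_C$ be the cone spanned by the forms $e^*\otimes e^*$, for all edges $e$ of $\Gamma_X$. It is a cone of both decompositions, by~\cite{Nam,AB}. It contains $\sigma_C$, and the sum of its primitive generators in $L^*\otimes L^*$ is an interior point of both cones. So an element of $\Pi$ which carries $\widehat\sigma_C$ to $\widehat\sigma_{C'}$ also carries $\sigma_C$ to $\sigma_{C'}$.

The quantities in Proposition~\ref{prop-periods}(a) and (b) are invariant under $\C\widehat\sigma_C$. Hence the proof of Theorem~\ref{thm-torelli} applies with $\widehat\sigma_C$ in place of $\sigma_C$. By Lemma~\ref{lem-unimod}, each $s_e$ is, up to a unit, the pullback of a monomial on $D_{\widehat\sigma_C}$. So $B\to D_{\widehat\sigma_C}$ is an embedding of germs, and the averaging argument of Theorem~\ref{thm-main} applies as well.
\end{proof}

\section{Spaces of weighted stable curves with other weights}\label{sec-other}

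In genus $0$, the obstruction found in~\cite{CHMR} is a wall with only one adjacent maximal cone, or a maximal cone of too small a dimension. In either case, some boundary stratum contains an affine line. This obstruction persists in every genus, for every choice of cover and of periods.

\begin{lemma}\label{lem-line}
If $w$ is not heavy/light, then there is a non-isotrivial family of $w$-stable curves over $\mathbb A^1$ with constant dual graph.
\end{lemma}

\begin{proof}
Let $w_1$ be the smallest weight. The index $1$ is not heavy, and $w_1+w_i\le1$ for every other index $i$ which is not heavy. Among the sets of non-heavy indices which contain $1$ and have weight greater than $1$, choose a minimal one, $T$. Then $|T|\ge3$. Pick distinct $i,j\in T\setminus\{1\}$. By minimality, $T\setminus\{i\}$ and $T\setminus\{j\}$ have weight at most $1$.

On $\P^1$, place $p_i$ at $0$, place $p_j$ at $1$, and place all other markings of $T$ at $t\in\mathbb A^1$. Attach this line at $\infty$ to a fixed smooth curve of genus $g$, which carries the remaining markings at distinct points. The resulting curve is $w$-stable for every $t$.
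\end{proof}

\begin{theorem}\label{thm-converse}
Let $\mathcal M'$ be a finite \'etale cover of the stack $\mathcal M_{g,w}$, and let $\overline{\mathcal M}{}'$ be the normalization of $\overline{\mathcal M}_{g,w}$ in it. Let $A'_{\Delta'}$ be a toroidal partial compactification of a mixed Shimura variety $A'$ of neat level. If there is a holomorphic map $\overline{\mathcal M}{}'\to A'_{\Delta'}$ with finite fibres which sends $\mathcal M'$ into $A'$, then $w$ is heavy/light.
\end{theorem}

\begin{proof}
Suppose otherwise, and take the family of Lemma~\ref{lem-line}. The boundary of $\overline{\mathcal M}_{g,w}$ has normal crossings~\cite{Uli}. Locally, each branch of $\overline{\mathcal M}{}'$ is therefore dominated by a cover obtained by taking roots of the smoothing parameters. It follows that the reduced preimage of a stratum is finite \'etale over that stratum. So our affine line lifts to $\overline{\mathcal M}{}'$.

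A monomial in a chart of $A'_{\Delta'}$ pulls back to a function which vanishes only on the boundary. This function is a unit times a monomial in the roots of the smoothing parameters. Hence the line maps into a single stratum of $A'_{\Delta'}$.

Up to a finite \'etale cover, that stratum is a torus bundle over a family of abelian varieties over a free quotient of a bounded domain~\cite[Chapters 3 and 7]{Pink}. Our map extends to $\P^1\to A'_{\Delta'}$, so it is meromorphic at infinity. Its projection to the base is constant, by Liouville's theorem. Its projection to the abelian variety is constant, since abelian varieties contain no rational curves. The remaining map to a torus is constant, since $\mathbb A^1$ has no nonconstant algebraic units. So the line is contracted, which is a contradiction.
\end{proof}

For heavy/light weights, such a finite map does exist, by Theorem~\ref{thm-main} and passage to a neat subgroup of $\Pi$. The heavy/light condition of~\cite{CHMR} is therefore both necessary and sufficient in positive genus.

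\end{document}
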